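\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\noindent {\em Proof.}}{\hfill $\Box$\medskip}
\numberwithin{thm}{section} \numberwithin{lem}{section}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{A growth result for the two-dimensional Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth solution of the Euler equations in a disc,
other than a rigid rotation, stretches the fluid at least linearly in
time. The same holds on closed hyperbolic surfaces and, with a smaller
exponent, on flat tori. This yields Yudovich's conjecture on the generic
growth of the vorticity gradient, with a rate.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of constant curvature $c=-1$ or
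$0$, or a compact convex domain in the plane with smooth boundary, in which
case $c=0$. Denote the area form by $\omega$. Let $u$ be a smooth solution
of the Euler equations
\[
\partial_t u+\nabla_u u=-\nabla p,\qquad \dv u=0,
\]
tangent to $\partial\Sigma$. The vorticity $\zeta$ is defined by
$du^\flat=\zeta\omega$, and $u_0,\zeta_0$ are the initial values. The flow
$\phi_t$ of $u$ is a geodesic in the group of area-preserving
diffeomorphisms, for the metric given by the kinetic energy \cite{ar}. If
$f$ belongs to this group and $\lambda_1\geq\lambda_2=1/\lambda_1$ are the
singular values of $df$, we put
\[
\Lambda(f)=\int_\Sigma(\lambda_1+\lambda_2)\,\omega .
\]
This is the area of the graph of $f$. It is comparable to $\|df\|_{L^1}$.

Yudovich \cite{yu1,yu2} conjectured that the gradient of the vorticity is
unbounded in time for typical initial data; see \cite{de} for a survey.
Since $\zeta(t)=\zeta_0\circ\phi_t^{-1}$, the underlying question is whether
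$d\phi_t$ has to grow. Koch \cite{ko} showed that growth of $d\phi_t$
implies instability.

Growth is known for special classes of data, for example from the work of
Nadirashvili \cite{na}, Morgulis, Shnirelman and Yudovich \cite{msy}, and
Kiselev and \v{S}ver\'ak \cite{ks}. Drivas, Elgindi and Jeong \cite{dej}
proved twisting and generic growth near stable steady flows on annular
surfaces. These results use a boundary condition, a symmetry or a nearby
steady state to keep control of the velocity. Shnirelman \cite{sh} and Said
\cite{sa} obtained Lyapunov functions from the singularities of data of
limited smoothness. Recently Alazard and Said \cite{as} proved that generic
smooth solutions lose regularity in infinite time. To our knowledge their
result gives no rate, and no rate of growth of $d\phi_t$ was known to hold
for all nontrivial smooth solutions on any of these surfaces.

In this paper we prove such a rate. No smallness, symmetry or genericity is
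assumed.

\begin{thm}\label{main}
Let $u$ be a smooth solution of the Euler equations on $\Sigma$.

(i) Suppose one of the following holds:
\begin{itemize}
\item $\Sigma$ is a disc and $\zeta_0$ is not constant;
\item $\Sigma$ is a convex domain, $\int_\Sigma\zeta_0\,\omega=0$ and
$u_0\not\equiv0$;
\item $\Sigma$ is a closed hyperbolic surface and $u_0\not\equiv0$.
\end{itemize}
Then there is a $c_0>0$ such that $\Lambda(\phi_t)\geq c_0t$ for all
$t\geq0$.

(ii) Suppose $\Sigma$ is a flat torus and $\zeta_0\not\equiv0$. Then
$\Lambda(\phi_t)\rightarrow\infty$ as $t\rightarrow\infty$, and there is a
$C$ such that for all $L>0$ and $t\geq 0$,
\[
\big|\{s\geq0:\Lambda(\phi_s)\leq L\}\big|\leq CL^3,\qquad
\int_0^t\|\Delta p(s)\|_{L^1}^2\,ds\leq C\Lambda(\phi_t).
\]
\end{thm}

The statement for the disc is optimal. Constant vorticity gives a rigid
rotation, and $\Lambda$ grows exactly linearly for every other radial flow.
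Some hypothesis is needed on convex domains, because the flow of constant
vorticity in an ellipse is periodic. On the torus $\Lambda(\phi_t)$ is at
least of order $t^{1/3}$ for most $t$, and at least of order $t$ if
$\|\Delta p\|_{L^1}$ stays away from zero.

For $k\geq1$ let $X^k$ be the Banach space of divergence-free fields $u_0$,
tangent to $\partial\Sigma$, with $\zeta_0\in C^k$. Its norm is
$\|u_0\|_{L^2}+\|\zeta_0\|_{C^k}$, where
$\|g\|_{C^k}=\max_{j\leq k}\sup|\nabla^jg|$.

\begin{thm}\label{generic}
Let $\gamma=1$ if $\Sigma$ is a disc or a closed hyperbolic surface, and
$\gamma=\frac13$ if $\Sigma$ is a flat torus. Let $k\geq1$ and let $h$ be a
positive continuous function with $h(t)=o(t^{k\gamma})$ as
$t\rightarrow\infty$. Then
\[
\limsup_{t\rightarrow\infty}\frac{\|\zeta(t)\|_{C^k}}{h(t)}=\infty
\]
for all $u_0$ in a dense $G_\delta$ subset of $X^k$.
\end{thm}

We do not know whether $\frac13$ can be replaced by $1$ on the torus.
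Theorem \ref{generic} does not assert genericity in the $C^\infty$
topology, and our method does not apply to the round sphere.

The proof comes from Wang's integral estimate for the mean curvature flow
of area-preserving maps \cite[Lemma 3.1]{w2}. His monotone quantity
$\int|H|^2/\eta$ turns out to be the kinetic energy of the evolving map plus
that of its inverse. We separate the two summands and carry out the
completion of squares for an arbitrary velocity field (Lemma \ref{square}).
The outcome is that the inner product of the fluid velocity with the mean
curvature of the graph of $\phi_t$ is monotone along every solution of the
Euler equations. The mean curvature flow itself is then used to bound this
inner product by the area of the graph (Lemma \ref{closed}).

The pointwise algebra in Lemma \ref{square} is Bernstein's classical device
for elliptic equations in two variables. The rotation angle that appears is
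the one studied by Ruelle \cite{ru}; for bi-Lipschitz maps it was estimated
in \cite{jo,aips}. The turning of the velocity of a steady flow was used in
\cite{ehsx}. The passage from Theorem \ref{main} to Theorem \ref{generic}
follows the method of \cite{ko,de}.

\section{Background material}

In Sections 2--4 we also allow $\Sigma$ to be the unit sphere, with $c=1$.
Integrals of functions over $\Sigma$ are taken with respect to $\omega$,
and $J$ is the rotation by $\pi/2$.

Let $f$ be a diffeomorphism of $\Sigma$ with $f^*\omega=\omega$. Write
$df=PR$, where $R:T_x\Sigma\rightarrow T_{f(x)}\Sigma$ is an oriented
isometry and $P$ is positive symmetric with eigenvalues
$\lambda_1,\lambda_2$. Set
\[
\eta=\frac{2}{\lambda_1+\lambda_2}\in(0,1],
\]
and define a one-form $\alpha_f$ by $\nabla R=\alpha_f\otimes JR$.

Take local unit vector fields $e$ near $x$ and near $f(x)$. Write
$\nabla e=\sigma\otimes Je$, so that $d\sigma=-c\,\omega$, and let
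$\vartheta$ be the angle from $e\circ f$ to $Re$. Then
\begin{equation}\label{alpha}
\alpha_f=d\vartheta+f^*\sigma-\sigma .
\end{equation}
In particular $\alpha_f$ is closed.

Now let $f=f_t$ move with a divergence-free velocity $u$, that is,
$\partial_tf=u\circ f$. Let $e_1,e_2$ be an oriented orthonormal eigenbasis
of $P$ for $\lambda_1,\lambda_2$, and put $B=\nabla u$,
$B_{ij}=\langle\nabla_{e_j}u,e_i\rangle$. Differentiating covariantly along
a trajectory, we have $(df)^{\cdot}=B\,df$ and $\dot R=\rho JR$ for some
function $\rho$ on the target. Hence
\[
\dot P+\rho PJ=BP .
\]
We take the antisymmetric part and the trace of this equation, and use
$PJ+JP=(\tr P)J$ and $B_{22}=-B_{11}$. This gives
\begin{equation}\label{rho}
\rho=\frac{\lambda_1B_{21}-\lambda_2B_{12}}{\lambda_1+\lambda_2},
\qquad |\dot\eta|\leq|B_{11}| .
\end{equation}
In the local frames $\rho\circ f=\partial_t\vartheta+\sigma(u)\circ f$.
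Thus (\ref{alpha}) and Cartan's formula give
\begin{equation}\label{dalpha}
\partial_t\alpha_f=d(\rho\circ f)-c\,f^*(i_u\omega).
\end{equation}

Next suppose $\Sigma$ is closed. The graph $\Gamma$ of $f$ is Lagrangian in
the K\"ahler--Einstein surface $(\Sigma\times\Sigma,\omega_1-\omega_2)$,
where $\omega_1,\omega_2$ are the area forms of the factors. Its area
element $d\mu$ satisfies $\omega_1|_\Gamma=\frac12\eta\,d\mu$. We denote its
second fundamental form and mean curvature vector by $A$ and $H$. In the
frames above, the complex volume form of the product restricts to $\Gamma$
as $-ie^{-i\vartheta}d\mu$. So $-\vartheta$ is the Lagrangian angle up to a
constant, and by (\ref{alpha}) $\alpha_f$ is, up to sign, the mean curvature
form $i_H(\omega_1-\omega_2)|_\Gamma$. In particular $|\alpha_f|=|H|$ in the
induced metric.

We use two facts about the mean curvature flow $\Gamma^\tau$ starting from
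$\Gamma$. By Wang's theorem \cite{w1} (see also \cite[Theorem 1.1]{w2}), it
exists smoothly for all $\tau\geq0$, and each $\Gamma^\tau$ is the graph of
an area-preserving diffeomorphism. By Smoczyk \cite{sm}, in the normal
parametrization the mean curvature form satisfies
\begin{equation}\label{smoczyk}
\partial_\tau\alpha=d(\dv\alpha)+c\,\alpha ,
\end{equation}
with the divergence taken in the induced metric.

Finally we recall the classical theory of the Euler equations
\cite{ka}, \cite[Chapter 17]{ta}. Data in $X^k$ give global solutions, which
are smooth if the data are smooth. The energy $\|u\|_{L^2}^2$ is constant,
$\zeta\circ\phi_t=\zeta_0$, and $\phi_t^*u^\flat-u_0^\flat$ is exact. If a
bounded sequence in $X^k$ converges in $L^2$ to $u_0\in X^k$, then at each
fixed time the flows and their inverses are bounded in $C^{k,1/2}$ and
converge uniformly. They therefore converge in $C^k$.

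\section{A monotonicity lemma}

The following identity holds for every pair $f,u$; no evolution equation is
involved. We write $\kappa\geq0$ for the curvature of $\partial\Sigma$.

\begin{lem}\label{square}
Let $f$ be area-preserving, and let $u$ be divergence-free and tangent to
$\partial\Sigma$, with vorticity $\zeta$. Define $\rho$ by (\ref{rho}) and
put $Q=\zeta\rho-\det B$. Then
\begin{equation}\label{Q}
Q\geq B_{11}^2+\frac14(\eta\circ f^{-1})^2\zeta^2,\qquad
(\det B)^2\leq2Q|B|^2,
\end{equation}
and
\begin{equation}\label{identity}
\int_\Sigma\zeta\rho=\int_\Sigma Q+\frac c2\int_\Sigma|u|^2
+\frac12\int_{\partial\Sigma}\kappa|u|^2 .
\end{equation}
\end{lem}

\begin{proof}
Put $a_i=\lambda_i/(\lambda_1+\lambda_2)$, $b_1=B_{21}$ and $b_2=-B_{12}$.
Then $a_1+a_2=1$, $a_1a_2=\eta^2/4$, and
\[
\zeta=b_1+b_2,\qquad \rho=a_1b_1+a_2b_2,\qquad \det B=b_1b_2-B_{11}^2 .
\]
We multiply out and complete the square:
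\[
\begin{split}
Q&=B_{11}^2+a_1b_1^2+a_2b_2^2\\
&=B_{11}^2+(a_1b_1-a_2b_2)^2+a_1a_2\,\zeta^2 .
\end{split}
\]
The second line is the first inequality of (\ref{Q}). Since
$a_1\geq\frac12$, the first line gives $|Be_1|^2=B_{11}^2+b_1^2\leq2Q$. The
second inequality then follows from $|\det B|\leq|Be_1||Be_2|$.

Because $\dv u=0$,
\begin{equation}\label{bochner}
\dv(\nabla_uu)=\tr(B^2)+c|u|^2=-2\det B+c|u|^2 .
\end{equation}
The outward normal component of $\nabla_uu$ on $\partial\Sigma$ is
$-\kappa|u|^2$. Integrating, we obtain
\begin{equation}\label{det}
\int_\Sigma\det B=\frac c2\int_\Sigma|u|^2
+\frac12\int_{\partial\Sigma}\kappa|u|^2,
\end{equation}
which is (\ref{identity}).
\end{proof}

Note also that $|B|^2=\zeta^2-2\det B$. So when $c=0$, (\ref{det}) gives
$\|B\|_{L^2}\leq\|\zeta\|_{L^2}$, and by (\ref{Q}) and Cauchy--Schwarz,
\begin{equation}\label{detQ}
\Big(\int_\Sigma|\det B|\Big)^2\leq2\|\zeta\|_{L^2}^2\int_\Sigma Q .
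\end{equation}

Now let $u$ solve the Euler equations and take $f=\phi_t$. If $\Sigma$ is
closed, define
\[
V(t)=\int_\Sigma u_0^\flat\wedge\alpha_{\phi_t}.
\]
If $\Sigma$ is a plane domain, take $e$ constant, let $\vartheta_t$ be the
continuous determination of the angle with $\vartheta_0=0$, and define
\[
V(t)=\int_\Sigma\zeta_0\,\vartheta_t .
\]
In both cases $V(0)=0$.

\begin{lem}\label{mono}
Along any smooth solution of the Euler equations,
\[
\frac{dV}{dt}=\int_\Sigma Q-\frac c2\int_\Sigma|u|^2
+\frac12\int_{\partial\Sigma}\kappa|u|^2 .
\]
In particular $V$ is nondecreasing when $c\leq0$.
\end{lem}

\begin{proof}
In a plane domain $\partial_t\vartheta_t=\rho\circ\phi_t$ and
$\zeta_0=\zeta\circ\phi_t$. Thus $V'=\int_\Sigma\zeta\rho$, and
(\ref{identity}) applies.

On a closed surface, (\ref{dalpha}) and Stokes' theorem give
\[
V'=\int_\Sigma(\rho\circ\phi_t)\,du_0^\flat
-c\int_\Sigma u_0^\flat\wedge\phi_t^*(i_u\omega).
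\]
The first integral is again $\int_\Sigma\zeta\rho$. In the second we may
replace $u_0^\flat$ by $\phi_t^*u^\flat$, since the difference is exact and
$i_u\omega$ is closed. As $u^\flat\wedge i_u\omega=|u|^2\omega$, we arrive at
$V'=\int_\Sigma\zeta\rho-c\int_\Sigma|u|^2$. Now use (\ref{identity}).
\end{proof}

We explain the relation with \cite{w2}, although it is not needed below.
When the graph of $f$ moves by mean curvature, $f$ moves with the velocity
$v$ given by $f^*(i_v\omega)=-\alpha_f$. Hence
$V=-\langle u,v\rangle_{L^2}$. For $u=v$, (\ref{dalpha}) and
(\ref{identity}) give
\[
\frac{d}{d\tau}\int_\Sigma|v|^2=-2\int_\Sigma Q+c\int_\Sigma|v|^2 .
\]
Adding the same formula for $f^{-1}$ recovers Wang's inequality, because
\[
\int_\Gamma\frac{|H|^2}{\eta}\,d\mu
=\frac12\int_\Sigma\big(|\partial_\tau f|^2+|\partial_\tau(f^{-1})|^2\big).
\]

\section{An estimate by the area of the graph}

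The form $\alpha_f$ involves two derivatives of $f$. We show that its
pairing with a fixed form is nevertheless bounded linearly by $\Lambda(f)$.

\begin{lem}\label{closed}
Let $\Sigma$ be closed, with $c=-1,0$ or $1$, and let $\beta$ be a smooth
one-form. There is a $C=C(\Sigma,\beta)$ such that
\[
\Big|\int_\Sigma\beta\wedge\alpha_f\Big|\leq C\Lambda(f)
\]
for every area-preserving diffeomorphism $f$.
\end{lem}

\begin{proof}
Write $d\beta=w\,\omega$ and pull $\beta$ and $w$ back to
$\Sigma\times\Sigma$ by the first projection. Run the mean curvature flow
from the graph of $f$ and set
\[
I(\tau)=\int_{\Gamma^\tau}\beta\wedge\alpha .
\]
We have to estimate $I(0)$. The area of $\Gamma^\tau$ decreases at the rate
$\int|H|^2d\mu$, so
\begin{equation}\label{area}
\operatorname{area}(\Gamma^\tau)\leq\Lambda(f),\qquad
\int_0^1\!\!\int_{\Gamma^\tau}|H|^2\,d\mu\,d\tau\leq\Lambda(f).
\end{equation}
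The sectional curvatures of $\Sigma\times\Sigma$ are bounded by $1$ in
absolute value. The Gauss equation and the Gauss--Bonnet theorem give
\[
\int_{\Gamma^\tau}|A|^2d\mu\leq\int_{\Gamma^\tau}|H|^2d\mu
+2\Lambda(f)+4\pi|\chi(\Sigma)| .
\]
Since $\Lambda(f)\geq2\operatorname{area}(\Sigma)$, it follows that
\begin{equation}\label{A}
\int_0^1\!\!\int_{\Gamma^\tau}(1+|A|^2)\,d\mu\,d\tau\leq C\Lambda(f).
\end{equation}

In the normal parametrization the restriction of $\beta$ evolves by
$d(\beta(H))+w\,i_H\omega_1$. The exact term does not contribute to $I'$,
because $\alpha$ is closed. Using (\ref{smoczyk}), Stokes' theorem and
$d\beta|_{\Gamma^\tau}=\frac12w\eta\,d\mu$, we compute
\[
\begin{split}
I'&=cI+\frac12\int_{\Gamma^\tau}w\eta\,\dv\alpha\,d\mu
+\int_{\Gamma^\tau}w\,i_H\omega_1\wedge\alpha\\
&=cI-\frac12\int_{\Gamma^\tau}\langle d(w\eta),\alpha\rangle\,d\mu
+\int_{\Gamma^\tau}w\,i_H\omega_1\wedge\alpha .
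\end{split}
\]
The form $\omega_1$ is parallel, so $|d\eta|\leq C|A|$. Moreover
$\eta\leq1$ and $|\alpha|=|H|\leq\sqrt2|A|$, and the restrictions of
$\beta$, $w$ and $dw$ are bounded in the induced metric. Therefore
\[
|I|+|I'|\leq C\int_{\Gamma^\tau}(1+|A|^2)\,d\mu .
\]
The lemma follows from $|I(0)|\leq\int_0^1(|I|+|I'|)\,d\tau$ and (\ref{A}).
\end{proof}

\begin{lem}\label{domain}
Let $\Sigma$ be a convex domain and let $\beta$ be a smooth one-form with
compact support in its interior. There is a $C=C(\Sigma,\beta)$ such that
\[
\Big|\int_\Sigma\beta\wedge\alpha_f\Big|\leq C\Lambda(f)
\]
whenever $f$ is a time-$t$ map of a smooth, time-dependent, divergence-free
field tangent to $\partial\Sigma$.
\end{lem}

\begin{proof}
After scaling, $\Sigma$ has area $2\pi$. By Moser's theorem for manifolds
with boundary \cite{ba}, we can identify $\Sigma$ with a closed unit
hemisphere by an area-preserving diffeomorphism. Primes refer to the
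spherical metric. Clearly $\Lambda'(f)\leq C\Lambda(f)$.

We first compare $\alpha_f$ and $\alpha'_f$. Write the spherical metric as
$\langle S\cdot,S\cdot\rangle$ with $S$ positive symmetric. In the
orthonormal frame obtained by applying $S^{-1}$ to the standard basis, the
matrix of $df$ is $(S\circ f)\,df\,S^{-1}$. A product of two positive
symmetric matrices has positive trace, so its rotation angle lies in
$(-\frac\pi2,\frac\pi2)$. Thus $\vartheta'-\vartheta$ has a smooth
determination $\varepsilon$ with $|\varepsilon|<\pi$. By (\ref{alpha}),
\[
\alpha'_f-\alpha_f=d\varepsilon+f^*\sigma'-\sigma',
\]
where $\sigma'$ is a fixed smooth form. Integrating the first term by parts,
we get
\begin{equation}\label{compare}
\Big|\int_\Sigma\beta\wedge(\alpha'_f-\alpha_f)\Big|\leq C\Lambda(f).
\end{equation}

Next we extend $f$ to the sphere by reflection, after a modification near
the equator. Let $x$ be the longitude and $y\geq0$ the height, so that the
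area form is $dx\wedge dy$. The field generating $f$ has a stream function
$\psi$ that vanishes at $y=0$. Fix a cutoff function $\chi_0$, equal to $1$
near $0$ and supported in $[0,1)$, and set
\[
\psi^\delta=\psi-\chi_0(y/\delta)\big(\psi-y\,\partial_y\psi(x,0)\big).
\]
This is linear in $y$ near the equator, so its odd extension to $S^2$ is
smooth. Let $f^\delta$ be its time-$t$ map, which commutes with the
reflection.

The last bracket vanishes to second order at $y=0$. Hence $\psi^\delta$ is
bounded in $C^2$, and $df^\delta$ is bounded, uniformly in $\delta$. Along
the trajectories of $\psi$ we have $|\dot y|\leq Ky$ for some $K$. Therefore
$f^\delta=f$ on $\{y>e^{Kt}\delta\}$. It follows that
$\Lambda'(f^\delta)\rightarrow2\Lambda'(f)$ as $\delta\rightarrow0$, and that
$\alpha'_{f^\delta}=\alpha'_f$ on the support of $\beta$ for small $\delta$.

We extend $\beta$ by zero and apply Lemma \ref{closed} on $S^2$ to
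$f^\delta$. In the limit,
$|\int_\Sigma\beta\wedge\alpha'_f|\leq C\Lambda'(f)$ with $C$ independent
of $f$. Together with (\ref{compare}) this proves the lemma.
\end{proof}

\section{Proof of the theorems}

We begin with Theorem \ref{main}. Constants may now depend on $u_0$.

\medskip
\noindent{\em Hyperbolic surfaces.} By Lemma \ref{mono}, conservation of
energy, and Lemma \ref{closed} with $\beta=u_0^\flat$,
\[
\frac t2\,\|u_0\|_{L^2}^2\leq V(t)\leq C\Lambda(\phi_t).
\]

\medskip
\noindent{\em Convex domains.} Assume $\int_\Sigma\zeta_0=0$ and
$u_0\not\equiv0$. Write $u=J\nabla\psi$ with $\psi=0$ on $\partial\Sigma$.
Then $\zeta=\Delta\psi$ and $\det B=\det D^2\psi$. Aleksandrov's maximum
principle \cite[Lemma 9.2]{gt} states that
\[
\pi\sup|\psi|^2\leq(\operatorname{diam}\Sigma)^2\int_\Sigma|\det D^2\psi| .
\]
On the other hand,
\[
\|u_0\|_{L^2}^2=-\int_\Sigma\psi\zeta\leq\|\zeta_0\|_{L^1}\sup|\psi| .
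\]
These two inequalities and (\ref{detQ}) give, at all times,
\[
\int_\Sigma Q\geq q:=\frac{\pi^2\|u_0\|_{L^2}^8}
{2(\operatorname{diam}\Sigma)^4\|\zeta_0\|_{L^1}^4\|\zeta_0\|_{L^2}^2}>0 .
\]
Since $\kappa\geq0$, Lemma \ref{mono} yields
$\int_\Sigma\zeta_0\vartheta_t\geq qt$.

By (\ref{rho}), $|\rho|\leq|B|$, and so
$\|\vartheta_t\|_{L^2}\leq t\|\zeta_0\|_{L^2}$. Because $\zeta_0$ has mean
zero, there is a smooth function $w$ of mean zero, compactly supported in
the interior, with
\[
\|w-\zeta_0\|_{L^2}\leq\frac{q}{2\|\zeta_0\|_{L^2}} .
\]
Then $w\,\omega=d\beta$ for a one-form $\beta$ compactly supported in the
interior. As $\alpha_{\phi_t}=d\vartheta_t$, Lemma \ref{domain} gives
\[
\frac{qt}2\leq\int_\Sigma w\,\vartheta_t
=\int_\Sigma\beta\wedge\alpha_{\phi_t}\leq C\Lambda(\phi_t).
\]

\medskip
\noindent{\em The disc.} Let $2m$ be the mean of $\zeta_0$, and let $R_s$ be
the rotation by the angle $s$ about the center. The velocity of
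$\tilde\phi_t=R_{-mt}\circ\phi_t$ is divergence-free and tangent to the
boundary. Its vorticity is $(\zeta_0-2m)\circ\tilde\phi_t^{-1}$. This is
transported by $\tilde\phi_t$ and the disc is simply connected, so
$\tilde\phi_t$ is also an Euler flow. Its vorticity has mean zero, and is
not identically zero if $\zeta_0$ is not constant. The previous case
applies, and $\Lambda(\tilde\phi_t)=\Lambda(\phi_t)$. This completes (i).

\medskip
\noindent{\em Flat tori.} Lemmas \ref{mono} and \ref{closed} give
\begin{equation}\label{torus}
\int_0^t\!\!\int_\Sigma Q\,ds=V(t)\leq C\Lambda(\phi_t).
\end{equation}
By (\ref{bochner}), $\Delta p=2\det B$. So the estimate for the pressure
follows from (\ref{detQ}) and (\ref{torus}).

By (\ref{Q}) and H\"older's inequality,
\[
\int_\Sigma Q\geq\int_\Sigma\frac{\zeta_0^2}{(\lambda_1+\lambda_2)^2}
\geq\frac{b}{\Lambda(\phi_t)^2},\qquad
b=\Big(\int_\Sigma|\zeta_0|^{2/3}\Big)^3>0 .
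\]
Let $E=\{s\geq0:\Lambda(\phi_s)\leq L\}$. For every $t\in E$, (\ref{torus})
gives $bL^{-2}|E\cap[0,t]|\leq CL$. Hence $|E|\leq CL^3/b$.

It remains to show that $\Lambda(\phi_t)\rightarrow\infty$. If $V$ is
unbounded, this follows from its monotonicity and (\ref{torus}). If $V$ is
bounded, then $\int_0^\infty Q(t,\phi_t(x))\,dt<\infty$ for almost every
$x$. Take such an $x$ with $\zeta_0(x)\neq0$. By (\ref{rho}) and (\ref{Q}),
both $\eta(\cdot,x)$ and its time derivative belong to $L^2(0,\infty)$.
Thus $\eta(t,x)\rightarrow0$. These points form a set of positive measure,
and Fatou's lemma gives
$\Lambda(\phi_t)=\int_\Sigma2/\eta\rightarrow\infty$. Theorem \ref{main} is
proved.

\medskip
We turn to Theorem \ref{generic}. For $N=1,2,\dots$ let
\[
F_N=\{u_0\in X^k:\|\zeta(t)\|_{C^k}\leq Nh(t)\text{ for all }t\geq1\}.
\]
These sets are closed, because $\zeta(t)=\zeta_0\circ\phi_t^{-1}$ depends
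continuously on $u_0$ in $C^k$. The conclusion of the theorem holds exactly
on the complement of their union. By Baire's theorem it is enough to show
that each $F_N$ has empty interior.

Suppose $F_N$ contains the ball of radius $\delta$ about $u_0$. Smooth
fields are dense, and those excluded in Theorem \ref{main} form a
finite-dimensional subspace. So we may assume that $u_0$ is smooth and that
Theorem \ref{main} applies to it.

Fix $t\geq1$ and let $\lambda$ be the maximum of $\lambda_1$ for $\phi_t$.
This is also the maximum of the operator norm of $d\phi_t^{-1}$. Choose an
interior point $x_0$ and a smooth function $\ell$ with
\[
\ell(x_0)=0,\qquad|d\ell(x_0)|=1,\qquad
|d(\ell\circ\phi_t^{-1})|\geq\frac\lambda2\ \text{ at }\phi_t(x_0).
\]
Let $0\leq\chi_1\leq1$ be a cutoff function, equal to $1$ near $x_0$ and
supported where $|d\ell|\leq2$. Put
\[
g_n=n^{-k}\chi_1\cos\Big(n\ell-\frac{k\pi}2\Big).
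\]
Then $g_n\rightarrow0$ uniformly and $\|g_n\|_{C^k}\leq2^k+o(1)$.

Let $u_0^n$ have vorticity $\zeta_0+2^{-k-1}\delta g_n$. On a closed surface
we subtract from $g_n$ its mean, which tends to zero, and keep the harmonic
part of $u_0$. For large $n$, $u_0^n$ belongs to the ball, and
$u_0^n\rightarrow u_0$ in $L^2$. Hence the inverse flows
$(\phi^n_t)^{-1}$ converge to $\phi_t^{-1}$ in $C^k$, and
\[
\limsup_{n\rightarrow\infty}\,2^{-k-1}\delta\,
\|g_n\circ(\phi_t^n)^{-1}\|_{C^k}
\leq Nh(t)+\|\zeta(t)\|_{C^k}\leq2Nh(t).
\]

We evaluate $\nabla^k(g_n\circ(\phi_t^n)^{-1})$ at $\phi_t^n(x_0)$. The term
in which all $k$ derivatives fall on the cosine is the $k$-th tensor power
of $d(\ell\circ(\phi_t^n)^{-1})$. Every other term carries a negative power
of $n$ and at most $k$ derivatives of $(\phi_t^n)^{-1}$, so it tends to
zero. We conclude that
\[
2^{-k-1}\delta\Big(\frac\lambda2\Big)^k\leq2Nh(t).
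\]
Since $\Lambda(\phi_t)\leq2\lambda\operatorname{area}(\Sigma)$ and $t\geq1$
was arbitrary, $\Lambda(\phi_t)=o(t^\gamma)$. This contradicts part (i) of
Theorem \ref{main} when $\gamma=1$, and the bound $|E|\leq CL^3$ of part
(ii) when $\gamma=\frac13$. Theorem \ref{generic} is proved.

\end{document}
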